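\documentclass[11pt,reqno]{article}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Reff}{\mathcal{R}_{\mathrm{eff}}}
\newcommand{\HF}{\mathrm{HF}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cU}{\mathcal{U}}
\DeclareMathOperator{\capa}{Cap}

\title{\textbf{Harmonic functions of polynomial growth on uniform infinite planar maps}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that on the uniform infinite planar quadrangulation and triangulation, the harmonic functions of growth at most $r^k$ almost surely form a space of dimension $O(k)$. This answers a question of Benjamini, Duminil-Copin, Kozma and Yadin (2015). The proof also shows that the effective resistance from the root to distance $r$ in these maps is at least of the predicted order $\log r$.
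\end{abstract}

\section{Introduction}

A function $u$ on the vertices of a connected, locally finite graph $G=(V,E)$ is \textbf{harmonic} if its value at each vertex is the average of its values at the neighbours, counted with multiplicity. Fix a vertex $o$, and write $\HF_k(G)$ for the space of harmonic functions with $|u(x)|=O((1+d(o,x))^k)$, where $d$ is the graph distance. The basic question about these spaces is whether they have finite dimension. For manifolds of non-negative Ricci curvature this was conjectured by Yau and proved by Colding and Minicozzi \cite{CM}; see also Li \cite{Li}. Their argument uses only volume doubling and a Poincar\'e inequality. It was adapted to graphs by Delmotte \cite{Delmotte} and to groups of polynomial growth by Kleiner \cite{Kleiner}, who deduced a new proof of Gromov's theorem. For planar graphs of non-negative curvature, Hua and Jost \cite{HuaJost} showed that the dimension is $O(k)$, as it is for $\ZZ^2$.

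For \emph{random} graphs the subject was initiated by Benjamini, Duminil-Copin, Kozma and Yadin \cite{BDKY}. They proved finite-dimensionality for a class of stationary random graphs that includes supercritical percolation clusters in $\ZZ^d$, where the exact dimensions were later found by Armstrong and Dario \cite{AD}. These graphs satisfy the hypotheses of Colding and Minicozzi at large scales.

The \textbf{uniform infinite planar triangulation} (UIPT) of Angel and Schramm \cite{AS} and the \textbf{uniform infinite planar quadrangulation} (UIPQ) of Krikun \cite{Krikun} are of a different nature. They are fractal at large scales, their degrees are unbounded, and the random walk on them is subdiffusive \cite{BC13}. What is known about their harmonic functions takes the form of Liouville theorems. Bounded harmonic functions are constant \cite{BC12}, as they are on every parabolic unimodular planar map of finite expected degree \cite{AHNR}. Positive harmonic functions are constant because the maps are recurrent, by a theorem of Gurel-Gurevich and Nachmias \cite{GGN}. Berestycki and van Engelenburg \cite{BvE} proved a Harnack inequality and showed that there is only one \textbf{potential kernel}, meaning a non-negative function that vanishes at $o$, is harmonic elsewhere, and has unit flux out of $o$. Van Engelenburg and Hutchcroft \cite{vEH} extended this uniqueness to every one-ended recurrent unimodular random rooted graph.

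Results of this kind rule out harmonic functions that grow slowly, but do not count those that grow faster. In the final section of \cite{BDKY} it is asked whether the harmonic functions of a prescribed polynomial growth on the UIPQ form a finite-dimensional space. We show that they do.

\begin{theorem}\label{T:main}
Let $(G,o)$ be the UIPQ or the UIPT. Almost surely there exists $C<\infty$ such that $\dim \HF_k(G)\leq Ck$ for every $k\geq 1$.
\end{theorem}

Planarity, recurrence and polynomial volume growth do not suffice for such a conclusion. Consider the comb obtained by attaching a half-line to each vertex of $\ZZ$. Each tooth gives a potential kernel, which increases by one at each step along the path from the origin up that tooth and is constant on the branches off this path. The differences of these kernels span an infinite-dimensional subspace of $\HF_1$.

The probabilistic input to Theorem~\ref{T:main} is an estimate on effective resistances. The resistance from $o$ to the complement of the ball $B(o,r)$ is expected to be of order $\log r$. A logarithmic lower bound holds for local limits of finite planar graphs of \emph{bounded} degree \cite{BS01,GGN}, and for the mated-CRT maps \cite{GMS}. For the UIPT, Gwynne and Miller \cite{GM} proved a polylogarithmic upper bound. In the other direction, the proof of recurrence in \cite{GGN} controls vertices of large degree only through the exponential tail of the degree distribution, which costs a logarithmic factor at each scale. The best quantitative form of recurrence for the UIPT and UIPQ that we know of is due to Lee \cite{Lee}, and gives doubly logarithmic divergence of the Green function. We obtain the predicted order. Write $p_t$ for the transition probabilities of simple random walk.

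\begin{theorem}\label{T:resistance}
Let $(G,o)$ be the UIPQ or the UIPT. There exists $C<\infty$ such that for every integer $r\geq 2$,
\[
\E\left[\frac{1}{\Reff(o\leftrightarrow V\setminus B(o,r))}\right]\leq \frac{C}{\log r}
\qquad\text{and}\qquad
\E\left[\frac{1}{\sum_{0\leq t<r^2}p_t(o,o)}\right]\leq \frac{C}{\log r}.
\]
\end{theorem}

We do not prove the matching upper bound on the resistance, nor that $\HF_k(G)$ contains a non-constant function when $k$ is large.

\medskip

\textbf{About the proof.}
The overall scheme resembles that of \cite{vEH}. There, two distinct potential kernels are used to build an additive cocycle, which is shown to grow linearly and is then compared with the effective resistance. Here we start from $n$ independent harmonic functions, and the additive quantity is the increment of the logarithm of their Gram determinant between two level sets of the potential kernel. We show in Section~\ref{sec:deterministic} that it grows linearly in the resistance, with slope of order at least $n^2$. In our setting the linear growth comes from planarity instead of ergodic theory. We run the determinant argument of \cite{CM,Li,Kleiner} in the square tiling defined by the potential kernel, where the Euclidean Poincar\'e inequality is available. The outcome is a discrete relative of the Denjoy--Carleman--Ahlfors theorem, and requires no assumption on vertex degrees or volume growth.

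Theorem~\ref{T:resistance} is proved in Section~\ref{sec:main}. The dual map has bounded degree, so \cite{GGN} provides a function of small energy on it. Transferring this function to the primal map is expensive near vertices of large degree. We show by a multi-valued map argument that the optimal function puts very little of its energy there: a vertex of large degree can be split in many more ways than it can be reassembled, while splitting changes the local energy by only a polynomial factor. We make no use of Liouville quantum gravity, in contrast to \cite{GM,GMS} and to the recent embedding theorems for tree-weighted maps in \cite{HY}.

\section{Counting harmonic functions on plane maps}
\label{sec:deterministic}

Nothing in this section is random. Throughout, $G=(V,E)$ is an infinite, connected, locally finite, one-ended graph without loops, properly embedded in the plane so that every face has degree at most $F$. Multiple edges are allowed, and $o$ is a fixed vertex. We write $\partial\Omega$ for the set of vertices outside $\Omega$ with a neighbour in $\Omega$. Our goal is the following bound.

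\begin{theorem}\label{T:dimension}
There exists $C_F<\infty$, depending only on $F$, with the following property. Let $(\Omega_j)_{j\geq1}$ be finite sets containing $o$ such that $T_j=\Reff(o\leftrightarrow V\setminus\Omega_j)\to\infty$, and let $\lambda\geq0$. Then the space of harmonic functions $u$ satisfying
\begin{equation}\label{eq:growth}
\max_{\partial\Omega_j}|u|=O\bigl(\exp(\lambda T_j)\bigr)\qquad\text{as $j\to\infty$}
\end{equation}
has dimension at most $C_F(1+\lambda)$.
\end{theorem}

\subsection{Potential kernels and square tilings}

Call a finite set $\Omega\ni o$ \textbf{simple} if $\Omega$ and $V\setminus\Omega$ are both connected. Fix a simple set $\Omega$, let $T=\Reff(o\leftrightarrow V\setminus\Omega)$, and let $\mathbf{G}_\Omega$ be the Green function of the walk killed on leaving $\Omega$. The \textbf{potential kernel of $\Omega$} is the function
\[
a(x)=a_\Omega(x)=\frac{\mathbf{G}_\Omega(o,o)-\mathbf{G}_\Omega(x,o)}{\deg(o)}.
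\]
It vanishes at $o$, is harmonic on $\Omega\setminus\{o\}$, and equals $T$ outside $\Omega$. We name the endpoints $e^-,e^+$ of each edge $e$ so that
\[
s_e:=a(e^+)-a(e^-)\geq0,
\]
and write $\nabla u(e)=u(e^+)-u(e^-)$. The numbers $s_e$ form the unit current flow from $o$ to $V\setminus\Omega$, so $s_e\leq1$ and hence
\begin{equation}\label{eq:lipschitz}
a(x)\leq d(o,x)\qquad\text{for every $x\in V$.}
\end{equation}

We use the square tiling theorem of Brooks, Smith, Stone and Tutte \cite{BSST}, in its cylindrical form \cite{BS96,Georgakopoulos}, for the finite plane graph obtained by contracting $V\setminus\Omega$. It assigns to each edge with $s_e>0$ a closed square
\[
S_e=I_e\times[a(e^-),a(e^+)]\subseteq(\RR/\ZZ)\times[0,T],
\]
where $I_e$ is an arc of length $s_e$, in such a way that the following hold.
\begin{enumerate}
\item[(T1)] The squares cover the cylinder and have disjoint interiors.
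\item[(T2)] If the top of $S_e$ and the bottom of $S_{e'}$ share a segment of positive length, then $e^+=(e')^-$.
\item[(T3)] If $S_e$ and $S_{e'}$ share a vertical segment of positive length, then $e$ and $e'$ lie on a common face of $G$.
\end{enumerate}
Property (T2) expresses the fact that the edges entering a vertex and the edges leaving it occupy the same arc. For (T3), note that if $t\in(0,T)$ is not a value of $a$ then $\{a<t\}$ and $\{a>t\}$ are connected, by the maximum principle. The edges between these two sets are therefore dual to a cycle, and their squares are laid around the circle at height $t$ in the order of this cycle.

Given $u:V\to\RR$, let $\tilde u$ be the function on the cylinder that on each square $S_e$ is an affine function of the height, equal to $u(e^-)$ at the bottom and to $u(e^+)$ at the top. It is defined almost everywhere and depends linearly on $u$. For $0\leq t<T$ we define the \textbf{energy below level $t$} by
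\[
\cE_t(u)=\sum_{e\,:\,a(e^+)\leq t}\nabla u(e)^2 .
\]
The next lemma is the usual Caccioppoli inequality, with a cutoff built from $a$.

\begin{lemma}\label{L:caccioppoli}
Let $u$ be harmonic, let $0\leq t<t+\eta\leq T$, and let $\ell_e$ be the length of $[a(e^-),a(e^+)]\cap[t,t+\eta]$. Then
\[
\cE_t(u)\leq \eta^{-2}\sum_e \ell_e^2\,|u(e^-)u(e^+)|.
\]
In particular, if $T\geq1$ then $\cE_{T-1}(u)\leq\max_{\partial\Omega}u^2$.
\end{lemma}

\begin{proof}
Let $\chi=\min\{1,\max\{0,(t+\eta-a)/\eta\}\}$. This function is supported in $\Omega$, equals one on $\{a\leq t\}$, and has $|\nabla\chi(e)|=\ell_e/\eta$. On each edge we have the identity
\[
\nabla(\chi u)(e)^2=\nabla u(e)\,\nabla(\chi^2u)(e)+u(e^-)u(e^+)\,\nabla\chi(e)^2 .
\]
The first term on the right sums to zero over $e$, because $u$ is harmonic and $\chi^2u$ has finite support. This proves the first claim.

For the second, take $t=T-1$ and $\eta=1$. By (T1) we have $\sum_e\ell_e^2\leq\sum_e s_e\ell_e=1$. Every edge with $\ell_e>0$ has both endpoints in $\Omega\cup\partial\Omega$, so the claim follows from the maximum principle.
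\end{proof}

\subsection{Energy doubles across a thin band}

We now show that, outside a subspace of codimension $O(N)$, the energy of a harmonic function doubles whenever the potential kernel increases by a constant multiple of $1/N$.

\begin{proposition}\label{P:band}
There exist integers $L$ and $C_1$, depending only on $F$, such that the following holds. For every integer $N\geq3$ and every $t\geq0$ with $t+2L/N<T$, the space of harmonic functions on $G$ has a subspace $\cU$ of codimension at most $C_1N$ with
\[
\cE_{t+2L/N}(u)\geq 2\,\cE_t(u)\qquad\text{for every $u\in\cU$.}
\]
\end{proposition}

\begin{proof}
Let $L\geq F$ be an integer, to be chosen at the end. Put $\delta=1/N$ and $\eta=L\delta$, and define $\ell_e$ as in Lemma~\ref{L:caccioppoli}. Up to a null set, the band $A=(\RR/\ZZ)\times(t,t+\eta)$ is a grid of $LN$ open \emph{boxes} of side $\delta$. Call an edge \emph{active} if $\ell_e>0$, \emph{large} if $s_e>\delta$, and \emph{small} if $s_e\leq\delta$. Call a face \emph{tall} if it contains an active edge and a large edge, which may be the same.

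We first count the tall faces. Walk around a tall face, starting from an active edge, until the first large edge is reached. Fewer than $F$ small edges come before it, so its square meets the heights $[t-F\delta,t+\eta+F\delta]$. This square therefore has area at least $\delta^2$ between the heights $t-(F+1)\delta$ and $t+\eta+(F+1)\delta$. By (T1) there are at most $(L+2F+2)N$ such squares, and so there are at most $2(L+2F+2)N$ tall faces.

Let $\cU$ consist of the harmonic functions $u$ that are constant on the vertices of each tall face and satisfy $\int_Q\tilde u=0$ for each box $Q$. Its codimension is at most $C_1N$, where $C_1=L+2F(L+2F+2)$.

Fix $u\in\cU$. For each edge $e$ let
\[
m_e=\sum_{f\ni e}\ \sum_{g\in f}|\nabla u(g)|,
\]
where $f$ runs over the one or two faces containing $e$ and $g$ runs over the edges of $f$. If $e$ is active and large then its faces are tall, so $m_e=0$. If $e$ is any active edge, then only faces that are not tall contribute to $m_e$. All edges of such a face are small, so its vertices satisfy $a\leq t+\eta+F\delta\leq t+2\eta$. Each $m_e$ has at most $2F$ terms, and each edge $g$ appears at most $2F$ times in total. By the Cauchy--Schwarz inequality,
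\begin{equation}\label{eq:m}
\sum_{e\text{ active}}m_e^2\leq 4F^2\,\cE_{t+2\eta}(u).
\end{equation}

Next we bound the total variation $|D\tilde u|(Q)$ of the piecewise affine function $\tilde u$ in a box $Q$. The interior of $S_e$ contributes at most $s_e|\nabla u(e)|\leq s_em_e$. By (T2) there are no jumps across horizontal sides. By (T3) the jump across a vertical side of $S_e$ is at most $m_e$, so these two sides contribute at most $2s_em_e$. Let $E(Q)$ be the set of small active edges whose squares meet $Q$. These squares lie in the concentric box of side $3\delta$, and hence have total area at most $9\delta^2$. Thus
\[
|D\tilde u|(Q)^2\leq\Bigl(3\sum_{e\in E(Q)}s_em_e\Bigr)^2\leq 81\,\delta^2\sum_{e\in E(Q)}m_e^2 .
\]
The Sobolev--Poincar\'e inequality in two dimensions \cite[Section 3.4]{AFP} states that $\int_Qw^2\leq C_0|Dw|(Q)^2$ for every function $w$ of bounded variation and mean zero on a square $Q$. The constant $C_0$ does not depend on $Q$, by scaling. Each small square meets at most four boxes, so
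\begin{equation}\label{eq:poincare}
\int_A\tilde u^2\leq 324\,C_0\,\delta^2\sum_{e\text{ active}}m_e^2 .
\end{equation}

Finally, let $e$ be active. On $S_e$ we have $|u(e^-)u(e^+)|\leq 2\tilde u^2+2m_e^2$. The set $S_e\cap A$ has area $s_e\ell_e\geq\ell_e^2$, and $m_e=0$ unless $\ell_e\leq\delta$. It follows that
\[
\ell_e^2\,|u(e^-)u(e^+)|\leq 2\int_{S_e\cap A}\tilde u^2+2\delta^2m_e^2 .
\]
Summing over $e$ and using Lemma~\ref{L:caccioppoli}, \eqref{eq:poincare} and \eqref{eq:m} gives
\[
\cE_t(u)\leq \frac{4F^2(648\,C_0+2)}{L^2}\,\cE_{t+2\eta}(u).
\]
It remains to choose $L$ so that the prefactor is at most $1/2$.
\end{proof}

\subsection{The determinant grows linearly}

\begin{proof}[Proof of Theorem~\ref{T:dimension}]
Replace $\Omega_j$ by the component of $o$ in $\Omega_j$, and then add all finite components of its complement. The result is simple because $G$ is one-ended. Its boundary is contained in the old boundary, and $T_j$ has not decreased. We may therefore assume that every $\Omega_j$ is simple.

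Let $W$ be a space of finite dimension $n$ consisting of harmonic functions that satisfy \eqref{eq:growth} and vanish at $o$. It suffices to bound $n$ by a multiple of $1+\lambda$. Put $N=\lfloor n/(2C_1)\rfloor$. We may assume that $N\geq3$, since otherwise $n<6C_1$. Choose $r_0$ so that the quadratic form
\[
\cE^0(u)=\sum_{e\subseteq B(o,r_0)}\nabla u(e)^2
\]
is positive definite on $W$, and fix a basis of $W$ that is orthonormal for $\cE^0$.

Take $\Omega=\Omega_j$ and $T=T_j>r_0+1$. For $r_0\leq t\leq T-1$, let $\Phi(t)$ be the logarithm of the determinant of $\cE_t$ in this basis. By \eqref{eq:lipschitz} we have $\cE_{r_0}\geq\cE^0$, so $\Phi(r_0)\geq0$. Hadamard's inequality, Lemma~\ref{L:caccioppoli} and \eqref{eq:growth} give
\begin{equation}\label{eq:upper}
\Phi(T-1)\leq 2n\lambda T+O(1),
\end{equation}
where the error is bounded uniformly in $j$.

Suppose that $r_0\leq t$ and $t'=t+2L/N\leq T-1$. All eigenvalues of $\cE_{t'}$ relative to $\cE_t$ on $W$ are at least one. By Proposition~\ref{P:band} and the min-max principle, at least $n-C_1N\geq n/2$ of them are at least two. Hence $\Phi(t')-\Phi(t)\geq(n/2)\log2$. Adding these increments yields
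\begin{equation}\label{eq:lower}
\Phi(T-1)\geq\frac{n\log 2}{2}\left\lfloor\frac{N(T-1-r_0)}{2L}\right\rfloor .
\end{equation}
Comparing \eqref{eq:upper} with \eqref{eq:lower} as $j\to\infty$ shows that $N\leq 8L\lambda/\log2$. Since $n<2C_1(N+1)$, the theorem follows.
\end{proof}

Although we do not need it for Theorem~\ref{T:main}, the bound takes its simplest form when growth is measured against a potential kernel of the infinite graph.

\begin{corollary}\label{C:kernel}
Let $a_\infty$ be a potential kernel of $G$ that tends to infinity, and let $\lambda\geq 0$. The harmonic functions with $|u|=O(\exp(\lambda a_\infty))$ form a space of dimension at most $C_F(1+\lambda)$.
\end{corollary}

\begin{proof}
Take $\Omega_j=\{a_\infty<j\}$. The function $a_\infty-a_{\Omega_j}$ is harmonic on $\Omega_j$, vanishes at $o$, and is at least $j-T_j$ on $\partial\Omega_j$. Hence $T_j\geq j$. The increments of $a_\infty$ along the edges leaving $\Omega_j$ are positive and sum to one, so $a_\infty\leq j+1\leq T_j+1$ on $\partial\Omega_j$. Theorem~\ref{T:dimension} now applies.
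\end{proof}

\begin{remark}
Every recurrent graph has a potential kernel tending to infinity \cite{NP}. For one-ended recurrent unimodular random graphs there is no other potential kernel \cite{vEH}, so the spaces in Corollary~\ref{C:kernel} are then canonical.
\end{remark}

\section{Proof of the main theorem}
\label{sec:main}

\subsection{Uniform maps and their duals}

A \textbf{rooted planar map} is a finite connected graph embedded in the sphere with a distinguished corner, considered up to orientation-preserving homeomorphism. The corner determines a root vertex and a root face, and it also roots the dual map.

Let $p\in\{3,4\}$. For even $n$, let $\cD_n$ be the set of rooted planar maps with $n$ vertices, all of degree $p$, and with no bridges. The last condition is automatic when $p=4$. The duals of these maps are the rooted loopless triangulations with $n$ faces if $p=3$, and the rooted quadrangulations with $n$ faces if $p=4$. Since there are no bridges, a face of degree $K$ has $K$ distinct edges and each edge lies on exactly two faces. Tutte's formulas \cite{Tutte62,Tutte63},
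\[
|\cD_{2j}|=\frac{2^{j+1}(3j)!}{j!\,(2j+2)!}\quad(p=3),
\qquad\qquad
|\cD_n|=\frac{2\cdot3^n(2n)!}{n!\,(n+2)!}\quad(p=4),
\]
show that
\begin{equation}\label{eq:ratio}
\sup_n\frac{|\cD_{n+2}|}{|\cD_n|}<\infty .
\end{equation}
The UIPT and the UIPQ are the local limits in distribution, as $n\to\infty$, of the dual of a uniform element of $\cD_n$ \cite{AS,Krikun}. (Thus our UIPT is the one of type~II.) Both are almost surely one-ended, and satisfy the assumptions of Section~\ref{sec:deterministic} with $F=p$.

We will use the following quantitative form of the Benjamini--Schramm recurrence theorem.

\begin{theorem}[{\cite[Section 3]{GGN}; see also \cite[Chapter 5]{Nachmias}}]\label{T:GGN}
There exists $C<\infty$ such that the following holds. Let $x_0$ be a uniformly chosen vertex of a finite connected planar graph with degrees at most four, and let $r\geq2$. With probability at least $1-Cr^{-1/3}\log r$ there is a set of vertices $U\ni x_0$ with $|U|\leq Cr$ and $\Reff(x_0\leftrightarrow U^c)\geq C^{-1}\log r$.
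\end{theorem}

Here the resistance to the empty set is infinite. Loops and multiple edges are allowed, since removing them changes resistances by a bounded factor. All vertices of a map in $\cD_n$ have the same number of corners, so the theorem applies to the root vertex of a uniform element of $\cD_n$.

\subsection{Large faces carry little energy}

Fix $q\in(0,1]$, and let $D\in\cD_n$ have root vertex $x_0$. For a function $\varphi$ on the vertices of $D$ and an edge $e$ with endpoints $x,y$, put
\[
\varepsilon_e(\varphi)=(\varphi(x)-\varphi(y))^2+q\bigl(\varphi(x)^2+\varphi(y)^2\bigr).
\]
We define the \textbf{massive capacity} of $D$ by
\[
\capa(D)=\min\Bigl\{\sum_e\varepsilon_e(\varphi):\varphi(x_0)=1\Bigr\}.
\]
The minimum is positive and is attained by a unique function $\varphi_D$, which takes values in $[0,1]$. We use a mass term in place of a boundary condition at distance $r$ because local changes to a map can alter distances far away. The \textbf{share} of a set of edges $P$ is
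\[
\sigma_D(P)=\frac{1}{\capa(D)}\sum_{e\in P}\varepsilon_e(\varphi_D).
\]
Thus $\sigma_D$ is a probability measure on the edges. Identifying each face with its set of edges, we have $\sum_f\sigma_D(f)=2$.

\begin{proposition}\label{P:share}
There exists $C<\infty$, independent of $n$ and $q$, such that if $D$ is uniform in $\cD_n$ then
\[
\E\sum_f\deg(f)^4\,\sigma_D(f)\leq C .
\]
\end{proposition}

This does not follow from tail bounds on the degrees, since $\sigma_D$ could a priori be concentrated on very atypical edges. The proof rests on the following stability property of minimizers. We use the same letter for a quadratic form and for its symmetric bilinear form.

\begin{lemma}\label{L:stability}
Let $X$, $Y$ and $Y'$ be non-negative quadratic forms on a finite-dimensional space, with $\Lambda^{-1}Y\leq Y'\leq\Lambda Y$. If $\varphi$ minimizes $X+Y$ and $\varphi'$ minimizes $X+Y'$ on the same affine subspace, then $Y(\varphi)\leq4\Lambda\,Y'(\varphi')$.
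\end{lemma}

\begin{proof}
Let $\xi=\varphi-\varphi'$. Minimality gives $X(\varphi,\xi)+Y(\varphi,\xi)=0$ and $X(\varphi',\xi)+Y'(\varphi',\xi)=0$. Subtracting and using $X(\xi)\geq0$, we find that $Y(\varphi,\xi)\leq Y'(\varphi',\xi)$. By the Cauchy--Schwarz inequality and the comparison between $Y$ and $Y'$,
\[
Y(\varphi)+Y'(\varphi')\leq Y(\varphi,\varphi')+Y'(\varphi,\varphi')\leq2\sqrt{\Lambda\,Y(\varphi)\,Y'(\varphi')}.
\]
Dropping the second term on the left gives the claim.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:share}]
Let $m=8$. Since $\sum_f\sigma_D(f)=2$, it suffices to prove that
\begin{equation}\label{eq:goal}
\E\sum_{f:\deg(f)=K}\sigma_D(f)\leq CK^{2-m}\qquad\text{for every $K\geq4m$.}
\end{equation}

\emph{The surgery.} Consider a triple $(D,f,J)$ in which $D\in\cD_n$, $f$ is a face of $D$ of degree $K$, and $J$ is a set of $2m$ edges of $f$. List the elements of $J$ as $e_1,\ldots,e_{2m}$ in order around $f$, starting from a reference edge fixed in advance for each pair $(D,f)$. Subdivide each $e_i$ by a new vertex. For each $i\leq m$, join the new vertices on $e_{2i-1}$ and $e_{2i}$ by a chord inside $f$, in such a way that the chords are disjoint. If $p=4$, contract every chord. Keeping the root corner, we obtain a map $D'\in\cD_{n'}$, where $n'=n+2m$ if $p=3$ and $n'=n+m$ if $p=4$.

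The face $f$ has been divided into a \emph{central face} and $m$ \emph{petals}, each of degree at most $K+3m\leq2K$. Each petal is separated from the central face by a \emph{gate}. The gate is the chord if $p=3$, and is a pair of opposite corners at the contracted chord if $p=4$. Let $P'$ be the set of edges of these $m+1$ faces. The edges of $D'$ outside $P'$ are exactly the edges of $D$ outside $f$.

\emph{The effect on the energy.} For $\varphi$ defined on the vertices of $D$, let
\[
X(\varphi)=\sum_{e\notin f}\varepsilon_e(\varphi),\qquad
Y(\varphi)=\sum_{e\in f}\varepsilon_e(\varphi),\qquad
Y'(\varphi)=\min\sum_{e\in P'}\varepsilon_e(\varphi),
\]
where the minimum is over extensions of $\varphi$ to the new vertices. These are non-negative quadratic forms. Each edge of $f$ has become a path of at most two edges of $P'$, so $Y\leq2Y'$.

For the reverse comparison, give every new vertex the value of $\varphi$ at one fixed vertex of $f$. Any two vertices $x,y$ of $f$ satisfy $(\varphi(x)-\varphi(y))^2\leq KY(\varphi)$ and $q\varphi(x)^2\leq Y(\varphi)$. At most $5m$ edges touch a new vertex, so
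\[
Y'\leq\bigl(1+5m(K+2)\bigr)Y\leq\Lambda Y,\qquad\text{where }\Lambda=10mK .
\]
In particular $\capa(D')\leq\Lambda\capa(D)$. The restriction $\varphi'$ of $\varphi_{D'}$ to the vertices of $D$ minimizes $X+Y'$ subject to $\varphi'(x_0)=1$, and $Y'(\varphi')=\sum_{e\in P'}\varepsilon_e(\varphi_{D'})$. Lemma~\ref{L:stability} therefore gives
\begin{equation}\label{eq:compare}
\sigma_D(f)\leq4\Lambda^2\,\sigma_{D'}(P').
\end{equation}

\emph{Undoing the surgery.} Fix $D'\in\cD_{n'}$ and an edge $g$ of $D'$. We claim that at most $4(2K)^m$ triples $(D,f,J)$ produce $D'$ with $g\in P'$. The triple is determined by the central face and its $m$ gates. Indeed, we recover it by opening the gates, that is, by deleting the chords or splitting the contracted vertices, and then erasing the resulting vertices of degree two.

One of the two faces containing $g$ is either the central face or a petal. If it is the central face, there are at most $(2K)^m$ ways to locate the gates among its sides or corners. If it is a petal, there are at most $2K$ ways to locate its gate. This determines the central face, and there are then at most $(2K)^{m-1}$ ways to locate the other gates. The claim follows.

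\emph{Counting.} Each pair $(D,f)$ belongs to $\binom{K}{2m}$ triples. Summing \eqref{eq:compare} over all triples and using the claim, we obtain
\begin{align*}
\binom{K}{2m}\sum_{D\in\cD_n}\ \sum_{f:\deg(f)=K}\sigma_D(f)
&\leq16\Lambda^2(2K)^m\sum_{D'\in\cD_{n'}}\sum_g\sigma_{D'}(\{g\})\\
&=16\Lambda^2(2K)^m\,|\cD_{n'}| .
\end{align*}
Since $\binom{K}{2m}\geq(K/2m)^{2m}$, and $|\cD_{n'}|/|\cD_n|$ is bounded by \eqref{eq:ratio}, this proves \eqref{eq:goal}.
\end{proof}

\subsection{The effective resistance is at least logarithmic}

\begin{proof}[Proof of Theorem~\ref{T:resistance}]
Fix $r\geq2$ and set $q=r^{-2}$. Let $D$ be uniform in $\cD_n$, and let $M$ be its dual, with root vertex $o$. Constants in this proof do not depend on $n$ or $r$.

On the event in Theorem~\ref{T:GGN}, we test $\capa(D)$ with the voltage that equals one at $x_0$ and zero outside $U$. This gives $\capa(D)\leq C/\log r+4qCr$. Testing with the indicator of $x_0$ shows that $\capa(D)\leq8$ always. Hence $\E[\capa(D)^2]\leq C(\log r)^{-2}$. Write $\varepsilon(f)=\sum_{e\in f}\varepsilon_e(\varphi_D)$ and
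\[
Z=\sum_f\deg(f)^2\,\varepsilon(f)=\capa(D)\sum_f\deg(f)^2\,\sigma_D(f).
\]
Two applications of the Cauchy--Schwarz inequality, followed by Proposition~\ref{P:share}, give
\begin{equation}\label{eq:Z}
\E Z\leq\E\bigl[\capa(D)^2\bigr]^{1/2}\,\E\Bigl[2\sum_f\deg(f)^4\sigma_D(f)\Bigr]^{1/2}\leq\frac{C}{\log r}.
\end{equation}

We now transfer $\varphi_D$ to $M$. For a vertex $v$ of $M$, let $f_v$ be the corresponding face of $D$, and let $\psi(v)$ be the maximum of $\varphi_D$ over the vertices of $f_v$. Then $\psi(o)=1$ and $q\psi(v)^2\leq\varepsilon(f_v)$. Moreover, every vertex $x$ of $f_v$ satisfies
\[
0\leq\psi(v)-\varphi_D(x)\leq\sqrt{\deg(v)\,\varepsilon(f_v)} .
\]
If $v$ and $w$ are adjacent then $f_v$ and $f_w$ share a vertex, so $(\psi(v)-\psi(w))^2$ is at most $\deg(v)\varepsilon(f_v)+\deg(w)\varepsilon(f_w)$. Summing over the edges and vertices of $M$ gives
\begin{equation}\label{eq:psi}
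\sum_e\nabla\psi(e)^2\leq Z\qquad\text{and}\qquad q\sum_v\deg(v)\psi(v)^2\leq Z .
\end{equation}

Let $\chi(v)=\max\{0,1-d(o,v)/r\}$. The function $\chi\psi$ equals one at $o$ and vanishes outside $B(o,r)$. By the Dirichlet principle and \eqref{eq:psi},
\begin{equation}\label{eq:first}
\frac{1}{\Reff(o\leftrightarrow B(o,r)^c)}\leq\sum_e\nabla(\chi\psi)(e)^2
\leq2\sum_e\nabla\psi(e)^2+\frac{2}{r^2}\sum_v\deg(v)\psi(v)^2\leq4Z .
\end{equation}

Similarly, the minimum of $\sum_e\nabla h(e)^2+q\sum_v\deg(v)h(v)^2$ over functions with $h(o)=1$ equals $\deg(o)/\sum_{t\geq0}(1+q)^{-t-1}p_t(o,o)$. By \eqref{eq:psi} this minimum is at most $2Z$. The strong Markov property shows that the expected number of visits to $o$ during any $r^2$ consecutive times is at most $\sum_{t<r^2}p_t(o,o)$. Since $(1+q)^{r^2}\geq2$, it follows that
\[
\sum_{t\geq0}(1+q)^{-t-1}p_t(o,o)\leq2\sum_{t<r^2}p_t(o,o),
\]
and hence that
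\begin{equation}\label{eq:second}
\frac{1}{\sum_{t<r^2}p_t(o,o)}\leq4Z .
\end{equation}

The left-hand sides of \eqref{eq:first} and \eqref{eq:second} are non-negative and depend only on the ball of radius $r^2+1$ around $o$ in $M$. By \eqref{eq:Z} their expectations are at most $C/\log r$ for every $n$. Local convergence and Fatou's lemma give the same bounds for the infinite map.
\end{proof}

\subsection{Completing the proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
Write $R_r=\Reff(o\leftrightarrow V\setminus B(o,r))$. By Theorem~\ref{T:resistance} and Fatou's lemma, the random variable
\[
\gamma=1+\liminf_{r\to\infty}\frac{\log r}{R_r}
\]
has finite mean, and so is almost surely finite. On this event there is a sequence $r_j\to\infty$ with $\log r_j\leq\gamma R_{r_j}$. Put $\Omega_j=B(o,r_j)$ and $T_j=R_{r_j}$, so that $T_j\to\infty$. For every $k\geq1$ and every $u\in\HF_k(G)$ we have
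\[
\max_{\partial\Omega_j}|u|=O(r_j^k)=O\bigl(\exp(k\gamma T_j)\bigr).
\]
Theorem~\ref{T:dimension}, applied with $F=4$, gives $\dim\HF_k(G)\leq C_4(1+k\gamma)\leq2C_4\gamma k$ for all $k\geq1$.
\end{proof}

\end{document}
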